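\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\av}{av}

\title[Boundary regularity for generated Jacobian equations]{A four-point estimate and regularity up to the boundary for generated Jacobian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study weak solutions of the second boundary value problem for generated Jacobian equations, with densities bounded away from zero and infinity. Under Loeper's maximum principle and the natural convexity of the two domains, we prove that the solution map is a bi-H\"older homeomorphism of the closed domains. The exponent is a dimensional constant divided by the density ratio. For a $C^3$ generating function, the solution also belongs to $W^{2,1+\epsilon}$ up to the boundary. This carries the interior theory of Guillen and Kitagawa to the boundary, under weaker hypotheses. To our knowledge the boundary results are new even for smooth transport costs satisfying (A3w).
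\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $X,Y\subset\R^n$ carry densities $\rho,\bar\rho$ of equal mass. A generating function $G(x,y,z)$ associates to a function $u$ on $X$ a map $T$, through the relations $G(x,T,Z)=u$ and $D_xG(x,T,Z)=Du$. We study the problem
\begin{equation}\label{GJE}\tag{GJE}
\bar\rho(T)\,|\det DT|=\rho,\qquad T(X)=Y .
\end{equation}
Trudinger \cite{Tru14} introduced this class of equations. It contains optimal transport, where $G=-c(x,y)-z$, and near-field problems of geometric optics. Our densities are measurable and bounded away from zero and infinity.

For the quadratic cost and convex domains, Caffarelli proved $C^{1,\alpha}$ regularity in the interior \cite{Caf92a} and up to the boundary \cite{Caf92b}. Savin and Yu \cite{SY} extended the $W^{2,1+\epsilon}$ estimate of \cite{DFS,Sch} to the boundary. For general costs, continuity requires the $c$-convexity of the target \cite{MTW} and the weak Ma--Trudinger--Wang condition (A3w), whose synthetic form is Loeper's maximum principle \cite{Loe}. Under the strong form of this condition, H\"older estimates are given in \cite{Loe,Liu,Ran22}, and Hong and Wang \cite{HW} have recently treated the boundary.

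Under the weak condition, the results for measurable densities on domains have been interior ones. H\"older estimates are due to Figalli, Kim and McCann \cite{FKM}, Guillen and Kitagawa \cite{GK15}, V\'etois \cite{Vet}, and Chen and Wang \cite{CW}. They require uniformly convex domains, or a larger domain around the source on which the structure conditions hold, or $n\le4$. De Philippis and Figalli \cite{DF} proved interior Sobolev estimates. The global results of \cite{TW,JT,Ran21} need smooth densities and smooth uniformly convex domains. The recent preprint \cite{OAI} proves bi-H\"older estimates for the squared distance on closed manifolds, where the obstacle is the cut locus rather than a boundary.

For \eqref{GJE}, Guillen and Kitagawa \cite[Theorems 2.3 and 2.4]{GK17} proved strict $G$-convexity and interior $C^{1,\alpha}$ regularity. They assume two quantitative quasiconvexity conditions, and that both supports are compactly contained in larger $G$-convex domains. They also assume that the solution is \emph{very nice}, meaning that all its supporting functions stay in an admissible range of heights. Rankin \cite{Ran21} removed the containment of the target for $G\in C^3$. We improve these results in the following ways.
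\begin{enumerate}
\item The estimates hold up to the boundary. The domains need not be smooth or strictly convex, and no convexity condition is imposed outside them.
\item Loeper's maximum principle replaces both quantitative conditions, for $G$ of class $C^2$ in the sense of \cite{GK17}.
\item Only the values of $u$ itself must lie in the admissible range.
\item The H\"older exponent of $T$ does not depend on $G$ or on the domains.
\item For $G\in C^3$ there is a global $W^{2,1+\epsilon}$ estimate.
\end{enumerate}

\subsection{Strategy: comparing masses inside the domains}
Take $G=x\cdot y-z$, let $v$ be the Legendre transform of $u$, and put $\Phi(x,y)=u(x)+v(y)-x\cdot y$. The main estimate is
\[
\Phi(x_2,y_1)\le K\big(\Phi(x_2,y_0)+\Phi(x_1,y_0)+\Phi(x_1,y_1)\big).
\]
Let $h$ be the sum on the right and $S=\{\Phi(\cdot,y_0)\le2h\}$. A homothetic copy of $S$ that gives definite weight to both $x_1$ and $x_2$ carries a fixed share of the mass of $S$. On its image $W$, both $\Phi(x_1,\cdot)$ and $\Phi(x_2,\cdot)$ are $O(h)$. Let $\mathcal C$ be the convex hull of $W$, $y_0$ and $y_1$. A fixed contraction of $\mathcal C$ toward $y_0$ receives mass only from $S$, so $W$ fills a fixed share of $\mathcal C$. The affine function $\Phi(x_2,\cdot)-\Phi(x_1,\cdot)$ is at least $-Ch$ on $\mathcal C$ and at most $Ch$ on $W$. Hence it is $O(h)$ at $y_1$.

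This argument never leaves $X\times Y$. It uses no centered sections, no localization theorem, and no estimate for the volume of a section in terms of its height. For this reason it adapts to general $G$. Comparing the mass of a section with that of its image goes back to Caffarelli \cite{Caf92b}; see also Jhaveri and Savin \cite{JS}. The passage from engulfing to H\"older continuity is a discrete form of an argument of Forzani and Maldonado \cite{FM}, which is also used in \cite{FKM,GK17}.

\subsection{Notation}
We write $|A|$ for Lebesgue measure and $B_r(x)$ for Euclidean balls. The constants $c_n,C_n$ depend only on $n\ge2$. A constant is \emph{structural} if it depends only on $n,G,X,Y$ and the interval $J_0$ below. It is \emph{universal} if it may also depend on the density bounds and on the radius $r$ below. The letters $c,C$ denote positive universal constants, and structural ones in Section \ref{sec:elements}.

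\section{Statement of main results}\label{sec:results}

\textbf{Structural assumptions.} Let $X,Y$ be closures of bounded connected Lipschitz domains in $\R^n$, and let $J$ be an open interval.

\smallskip
(I) $G$ is $C^1$ on $X'\times Y'\times\R$, where $X',Y'$ are open neighborhoods of $X,Y$. The second derivatives of $G$ that involve two different variables among $x,y,z$ exist and are continuous. Moreover $G_z<0$, and $J\subset G(x,y,\R)$ on $X\times Y$.

\smallskip
For $a\in J$ define $H$ by $G(x,y,H(x,y,a))=a$, and set
\begin{gather*}
q_{x,a}(y)=D_xG(x,y,H(x,y,a)),\qquad p_{y,z}(x)=-\frac{D_yG}{G_z}(x,y,z),\\
E_{ij}=G_{x_iy_j}-\frac{G_{x_iz}G_{y_j}}{G_z},\qquad X_{y,z}=\{x\in X: G(x,y,z)\in J\}.
\end{gather*}
We assume the following for all $(x,y,a)\in X\times Y\times J$, with $z=H(x,y,a)$.

\smallskip
(II) $\det E(x,y,z)\ne0$, the map $q_{x,a}$ is injective on $Y$, and $p_{y,z}$ is injective on $X_{y,z}$.

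\smallskip
(III) $q_{x,a}(Y)$ is convex. Any two points of $X_{y,z}$ are joined by a continuous curve $x_s$ in $X$ such that $p_{y,z}(x_s)$ is affine in $s$.

\smallskip
Such a curve is a \emph{segment} with respect to $(y,z)$. Likewise, $y_t$ is a segment with respect to $(x,a)$ if $q_{x,a}(y_t)$ is affine in $t$. Segments are parametrized by $[0,1]$, and their \emph{length} is measured in the chart $p$ or $q$.

\smallskip
(IV) (Loeper's maximum principle.) Let $y_t$ be a segment with respect to $(x,a)$, let $x'\in X$, and put $g(t)=G(x',y_t,H(x,y_t,a))$. If $g([0,1])\subset J$, then $g(t)\le\max\{g(0),g(1)\}$.

\smallskip
Let $u$ be continuous on $X$, with values in a compact interval $J_0\subset J$. Define
\[
v(y)=\max_{x\in X}H(x,y,u(x)),\qquad \Phi(x,y)=v(y)-H(x,y,u(x))\ge0 .
\]
Then $G(\cdot,y,v(y))\le u$, with equality at $x$ exactly when $\Phi(x,y)=0$. In that case we say that $x$ and $y$ are \emph{in contact}. Let $\Gamma=\{\Phi=0\}$. The function $u$ is \emph{$G$-convex} if every $x\in X$ is in contact with some $y\in Y$. A $G$-convex $u$ is a \emph{weak solution} of \eqref{GJE} if some measure on $\Gamma$ has marginals $\mu=\rho\,dx$ and $\nu=\bar\rho\,dy$.

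Put $X_0=\spt\mu$, $Y_0=\spt\nu$ and $\Gamma_0=\Gamma\cap(X_0\times Y_0)$. By compactness, $\Gamma_0$ projects onto $X_0$ and onto $Y_0$. Our last assumption concerns the data.

\smallskip
(V) $u$ is a weak solution, $\rho\le\Lambda$ on $X$, and $0<\bar\lambda\le\bar\rho\le\bar\Lambda$ on $Y_0$. For every $x\in X_0$ the set $q_{x,u(x)}(Y_0)$ is convex.

\smallskip
Fix $\lambda\in(0,\Lambda]$, and for $r>0$ put
\[
X_r=\{x\in X:\rho\ge\lambda\text{ a.e. on }X\cap B_r(x)\}\subset X_0,\qquad \kappa=\frac{\Lambda\bar\Lambda}{\lambda\bar\lambda}.
\]
The set $X_r$ may meet $\partial X$, and $X_0$ need not be convex. The first result is the pointwise estimate.

\begin{thm}\label{thm:four}
Assume (I)--(V). There is a universal $K\ge1$ such that, if $(x_0,y_0)\in\Gamma_0$ and $x_0\in X_r$, then for all $x_1\in X_0$, $x_2\in X$ and $y_1\in Y_0$,
\begin{equation}\label{four}
\Phi(x_2,y_1)\le K\big(\Phi(x_2,y_0)+\Phi(x_1,y_0)+\Phi(x_1,y_1)\big).
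\end{equation}
\end{thm}

The second result gives strict convexity and H\"older continuity.

\begin{thm}\label{thm:local}
Assume (I)--(V), and let $\alpha=c_n/\kappa$. Each $x_0\in X_r$ is in contact with exactly one point $y_0=T(x_0)$ of $Y_0$, and
\begin{equation}\label{strict}
|x-x_0|\le C\,\Phi(x,y_0)^{\alpha}\ \ (x\in X),\qquad |y-y_0|\le C\,\Phi(x_0,y)^{\alpha}\ \ (y\in Y_0).
\end{equation}
For $x,x'\in X_r$ we have
\begin{equation}\label{holder}
|T(x)-T(x')|\le C|x-x'|^\alpha,\qquad |x-x'|\le C|T(x)-T(x')|^\alpha .
\end{equation}
On $X_r$ the function $u$ is differentiable and $Du(x)=q_{x,u(x)}(T(x))$. If $D_xG$ is $\gamma$-H\"older in $x$, locally uniformly in $(y,z)$, then $Du$ is $\min\{\alpha,\gamma\}$-H\"older on $X_r$.
\end{thm}

If the supports are the whole domains, then (III) gives the convexity in (V), and $X_r=X$. We obtain the following global statements.

\begin{thm}\label{thm:global}
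Assume (I)--(IV). Let $u$ be a weak solution with $\lambda\le\rho\le\Lambda$ on $X$ and $\bar\lambda\le\bar\rho\le\bar\Lambda$ on $Y$, where $\lambda,\bar\lambda>0$. Then $\Gamma$ is the graph of a homeomorphism $T:X\to Y$, and
\[
\|T\|_{C^{\alpha}(X)}+\|T^{-1}\|_{C^\alpha(Y)}\le C,\qquad \alpha=c_n/\kappa .
\]
Moreover $u\in C^1(X)$, and $u\in C^{1,\min\{\alpha,\gamma\}}(X)$ if $D_xG$ is $\gamma$-H\"older in $x$ as above.
\end{thm}

\begin{thm}\label{thm:sobolev}
In Theorem \ref{thm:global}, suppose also that $G\in C^3$. Then $\|u\|_{W^{2,1+\epsilon}(\intr X)}\le C$ for a universal $\epsilon>0$.
\end{thm}

\begin{rem}
Theorem \ref{thm:local} covers the setting of \cite[Sections 7 and 8]{GK17}. The assumptions made there give (I)--(III), and their condition ($G^*$-QQConv) with $t'=0$ gives (IV). They work on manifolds, but the charts $p,q$ take their domains onto convex bodies in $\R^n$.

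Their Aleksandrov solutions are weak solutions in our sense. To see this, let $\nu$ be Lebesgue measure on $\partial_Gu(X_0)$. The function $v$ is Lipschitz. If it is differentiable at an interior point $y$, every $x$ in contact with $y$ satisfies $p_{y,v(y)}(x)=Dv(y)$. So this $x=R(y)$ is unique, and $(R,\mathrm{id})_\#\nu$ is the required measure on $\Gamma$.

Finally, at an interior point $x_0\in X_r$, every $y\in Y$ in contact with $x_0$ satisfies $q_{x_0,u(x_0)}(y)=Du(x_0)$, and so equals $T(x_0)$. Thus \eqref{strict} is a quantitative form of strict $G$-convexity.
\end{rem}

\begin{rem}
Wang's examples \cite{Wan} show that $\alpha$ and $\epsilon$ must tend to zero as $\kappa\to\infty$, already for the quadratic cost. We do not claim that the rate $1/\kappa$ is optimal. We also do not know whether a Sobolev estimate for $T$ holds under (I) alone.
\end{rem}

\subsection{Overview of the rest of the paper}
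Section \ref{sec:examples} gives two examples. Section \ref{sec:elements} derives the consequences of (IV) that we need. Theorem \ref{thm:four} is proved in Section \ref{sec:four}, Theorems \ref{thm:local} and \ref{thm:global} in Section \ref{sec:holder}, and Theorem \ref{thm:sobolev} in Section \ref{sec:sobolev}.

\section{Examples}\label{sec:examples}

\subsection{Optimal transport}
Let $G=-c(x,y)-z$ and $J=\R$. Then (II) says that $c$ is bi-twisted and nondegenerate, and (III) says that $X$ and $Y$ are mutually $c$-convex. For $c\in C^4$, condition (IV) follows from (A3w); see \cite{Loe} or \cite[Theorem 2.5]{GK17}. Kantorovich potentials are weak solutions. So under (A3w), the optimal map between densities bounded above and below on mutually $c$-convex domains is bi-H\"older up to the boundary. Both potentials are globally $C^{1,\alpha}$ and $W^{2,1+\epsilon}$. By \cite{Loe,MTW}, neither (A3w) nor the convexity assumption can be dropped.

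\subsection{A near-field reflector}
A vertical beam reflected onto a horizontal plane corresponds to $G=\frac12(z^{-1}-z|x-y|^2)$ and $J=(0,\infty)$. Here $z>0$, and we use $\log z$ as the variable in (I). With $q=q_{x,a}(y)$, one finds $|q|<1$ and
\[
y-x=\frac{2aq}{1-|q|^2},\qquad G(x',y,H(x,y,a))=a+\ip{q}{x'-x}-\frac{1-|q|^2}{4a}|x'-x|^2 .
\]
The last expression is convex in $q$, which gives (IV). On $X_{y,z}$, the map $p_{y,z}$ is a constant multiple of the vector $\xi$ with $|\xi|<1$ and $z(x-y)=\xi/(1+\sqrt{1-|\xi|^2})$. These formulas give (II). They also show that both charts take half-spaces containing the base point to convex sets. So (III) holds when $X=Y$ is any convex body. Theorems \ref{thm:global} and \ref{thm:sobolev} then apply to every positive solution, even if its supporting paraboloids cross the target plane over $X$. Such a solution is not very nice.

\section{Elements of generating functions}\label{sec:elements}

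In this section we assume (I)--(IV), and $u$ is $G$-convex.

\subsection{Coordinates}
Let $J_k$ be the closed $k\epsilon_0$-neighborhood of $J_0$, where $\epsilon_0>0$ is chosen so that $J_3\subset J$. All values of $z$ below lie in a fixed compact interval. There $|G_z|$ is bounded above and below, and the derivatives in (I) are uniformly continuous. The functions $u$, $v$ and $\Phi$ are Lipschitz with structural constants. Differentiation gives
\[
Dq_{x,a}=E,\qquad Dp_{y,z}=E^{\top}/|G_z|,\qquad D_yH(x,y,a)=p_{y,H(x,y,a)}(x).
\]
By (II) and compactness, $q_{x,a}$ is uniformly bi-Lipschitz on $Y$ for $a\in J_3$. Likewise $p_{y,z}$ is uniformly bi-Lipschitz on $\{x\in X: G(x,y,z)\in J_3\}$.

Suppose $G(x,y,z)\in J_2$. Choose structural radii $\delta_2\ll\delta_1\ll1$ and put
\[
\mathcal K=p_{y,z}(X\cap B_{\delta_1}(x))\cap B_{\delta_2}(p_{y,z}(x)).
\]
This set is convex. Indeed, a segment given by (III) between two of its points stays within $C\delta_2$ of $x$ as long as it is in $B_{\delta_1}(x)$, so it never leaves that ball. Since $X$ is Lipschitz, $\mathcal K$ contains a ball of structural radius. The same holds for $q_{x,a}(Y)\cap B_{\delta_2}(q_{x,a}(y))$. We call these sets \emph{convex pieces}.

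We use two families of functions:
\[
g(y)=G(x',y,H(x,y,a)),\qquad f(x)=H(x,y',G(x,y,z)).
\]
The \emph{primal} function $g$ is read in the chart $q_{x,a}$, with $a\in J_2$, and its \emph{height} at $y$ is $g(y)$. The \emph{dual} function $f$ is read in the chart $p_{y,z}$, and its height at $x$ is $G(x,y,z)$. With $\zeta=H(x,y,a)$ and $b=G(x,y,z)$,
\begin{equation}\label{grad}
\begin{aligned}
Dg(y)&=|G_z(x',y,\zeta)|\,\big(p_{y,\zeta}(x')-p_{y,\zeta}(x)\big),\\
Df(x)&=|H_a(x,y',b)|\,\big(q_{x,b}(y')-q_{x,b}(y)\big).
\end{aligned}
\end{equation}
So, where the height lies in $J_3$,
\begin{equation}\label{gradsize}
c|x'-x|\le|Dg|\le C|x'-x|,\qquad c|y'-y|\le|Df|\le C|y'-y| .
\end{equation}
Write the differences in \eqref{grad} as integrals of $Dp$ and $Dq$ along paths of length at most $C|x'-x|$ and $C|y'-y|$. This shows that $Dg/|x'-x|$ and $Df/|y'-y|$ have a structural modulus of continuity, and the same holds for the gradients in the charts. If $G\in C^3$, the modulus is Lipschitz.

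The mean value theorem relates these functions to $\Phi$. If $m=G(\cdot,y_0,v(y_0)-h)$ and $f_y=H(\cdot,y,m(\cdot))$, then wherever $m\in J_3$,
\begin{equation}\label{idf}
v(y)-f_y(x)=\Phi(x,y)+\omega\,\big(h-\Phi(x,y_0)\big),\qquad \omega=\frac{|G_z(x,y_0,z')|}{|G_z(x,y,z'')|}.
\end{equation}
Here $z'$ lies between $H(x,y_0,u(x))$ and $H(x,y_0,m(x))$, and $z''$ between $H(x,y,u(x))$ and $H(x,y,m(x))$. If $\ell_y=G(\cdot,y,H(x_1,y,u(x_1)))$, then
\begin{equation}\label{idg}
\ell_y(x)-u(x)=\omega'\,\big(\Phi(x_1,y)-\Phi(x,y)\big),\qquad \omega'=|G_z(x,y,z')|,
\end{equation}
with $z'$ between $v(y)-\Phi(x_1,y)$ and $v(y)-\Phi(x,y)$.

\subsection{Convexity of sections}
The next two lemmas are variants of known facts; compare \cite[Section 4]{GK17} and \cite{LT}. We prove them because our hypotheses on the heights are weaker.

\begin{lem}\label{lem:barrier}
Let $\Sigma\subset X$ be connected, $\psi:\Sigma\to J$ continuous, $x\in\Sigma$ and $a\in J$. Then the set of $y\in Y$ with $G(\cdot,y,H(x,y,a))\le\psi$ on $\Sigma$ is convex in the chart $q_{x,a}$.
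\end{lem}

\begin{proof}
Let $y_t$ be a segment joining two points of the set, and $\ell_t=G(\cdot,y_t,H(x,y_t,a))$. The set $\Sigma'=\{x'\in\Sigma:\max_t\ell_t(x')\le\psi(x')\}$ is closed in $\Sigma$ and contains $x$. If $x'\in\Sigma$ is close to a point of $\Sigma'$, then $\max_t\ell_t(x')<\sup J$. A maximal interval of $t$ on which $\ell_t(x')>\psi(x')$ would then contradict (IV). So $\Sigma'$ is also open, and $\Sigma'=\Sigma$.
\end{proof}

For $y\in Y$ and $h\ge0$ define the \emph{section}
\[
S_h(y)=\{x\in X:\Phi(x,y)\le h\}=\{u\le m\},\qquad m=G(\cdot,y,v(y)-h).
\]
We have $m\le u+Ch$ on $X$. Fix a structural $h_0>0$ such that $\max\{u,m\}$ takes values in $J_1$ for $h\le h_0$.

\begin{lem}\label{lem:sections}
Dual functions are quasiconvex on convex pieces. For $h\le h_0$, the section $S_h(y)$ is convex in the chart $p_{y,v(y)-h}$. In particular it is connected.
\end{lem}

\begin{proof}
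Let $m=G(\cdot,y,z)$, $p=p_{y,z}$, $f=H(\cdot,y',m(\cdot))$ and $x,x_1\in X_{y,z}$. Let $y_t$ be the segment from $y$ to $y'$ with respect to $(x,m(x))$, and $\ell_t=G(\cdot,y_t,H(x,y_t,m(x)))$. Then $\ell_0=m$ and $\ell_1=G(\cdot,y',f(x))$. By \eqref{grad}, the gradient $\nabla f(x)$ in the chart $p$ is a positive multiple of $\dot y_0$. Also $\partial_t\ell_t(x_1)|_{t=0}$ is a positive multiple of $\ip{\dot y_0}{p(x_1)-p(x)}$. Hence
\begin{equation}\label{first}
\ell_t(x_1)\le m(x_1)\text{ for all }t\quad\Longrightarrow\quad\ip{\nabla f(x)}{p(x_1)-p(x)}\le0 .
\end{equation}

Suppose $x,x_1$ belong to one convex piece and $f(x_1)\le f(x)$. Then $\ell_1(x_1)\le m(x_1)$, and $\ell_t(x_1)\in J$ for all $t$ because $\delta_2$ is small. So (IV) gives the hypothesis of \eqref{first}. The resulting inequality is the first order criterion for quasiconvexity.

Now let $z=v(y)-h$ and $S=S_h(y)$. Suppose that a segment $x_s$ with endpoints $x_0,x_1\in S$ leaves $S$. Choose $s_0<s_2$ with $x_{s_0}\in S$, $x_{s_2}\notin S$, and $x_s\in X_{y,z}$ on $[s_0,s_2]$. Let $y'$ be in contact with $x_{s_2}$. Then $f\le v(y')$ on $S$, while $f(x_{s_2})>v(y')$. So there is $s\in(s_0,s_2)$ with $f(x_s)>v(y')$ and $\frac{d}{ds}f(x_s)>0$. Take $x=x_s$ above. Then $\ell_1\le G(\cdot,y',v(y'))\le u$, and Lemma \ref{lem:barrier} gives $\ell_t\le\max\{u,m\}$ on $X$. Thus $\ell_t(x_1)\le m(x_1)$, and \eqref{first} gives $\frac d{ds}f(x_s)\le0$, a contradiction.
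\end{proof}

\subsection{Almost convexity on short segments}
The next lemma replaces quantitative quasiconvexity. Jeong \cite{Jeo} studied the implication from Loeper's condition to quantitative quasiconvexity for $C^2$ costs, and the device of sliding an endpoint to a level set appears there. We need a different inequality, with a small error, and do not use his result.

\begin{lem}\label{lem:AC}
For each $\eta\in(0,1)$ there is $\delta(\eta)>0$, otherwise structural, with the following property. Let $\phi(t)$ be a primal or dual function along a segment of length at most $\delta(\eta)$, with height in $J_2$ at some point. Then
\begin{equation}\label{AC}
\phi(t)\le(1-t)\phi(0)+t\phi(1)+\eta\,|\phi(1)-\phi(0)| .
\end{equation}
If $G\in C^3$, one can take $\delta(\eta)=c\eta$.
\end{lem}

For $\eta\le t\le1-\eta$ the right side of \eqref{AC} is nondecreasing in $\phi(0)$ and in $\phi(1)$. So these two values may be replaced by upper bounds, and we do this without further comment.

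\begin{proof}
In the chart, $\phi(t)=F(p_t)$ with $p_t=(1-t)p_0+tp_1$. Here $F$ is $C^1$ and quasiconvex on a convex piece $\mathcal K$, by (IV) or Lemma \ref{lem:sections}. The set $\mathcal K$ has diameter at most $1$ and contains a closed ball with center $\bar p$ and structural radius $r_0$.

We may assume $d:=F(p_1)-F(p_0)\ge0$. By \eqref{gradsize}, either $F$ is constant or we can scale it so that $\xi=\nabla F(p_0)$ is a unit vector. Put $L=|p_1-p_0|$. Then $|\nabla F-\xi|\le\epsilon$ on $\mathcal K\cap \overline{B_{2L}(p_0)}$, where $\epsilon\to0$ uniformly as $L\to0$, and $\epsilon\le CL$ if $G\in C^3$. Assume $L\le r_0$ and $\epsilon\le r_0/4$. We prove \eqref{AC} with $\eta=8\epsilon/r_0$.

If $d\ge r_0L/4$, then $\phi$ differs from its linear interpolant by at most $\epsilon L\le4\epsilon d/r_0$, and we are done. Suppose $d<r_0L/4$. Put $e_0=\bar p+r_0\xi-p_0$ and $e_1=\bar p-r_0\xi-p_1$. Then $|e_i|\le1$ and $\ip\xi{e_0}-\ip\xi{e_1}\ge2r_0-L\ge r_0$, so one of the following two cases occurs.

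\emph{Case 1: $b:=\ip\xi{e_0}\ge r_0/2$.} Let $\tau=d/(b+\epsilon)\le L$. Then $p_0+\tau e_0\in\mathcal K$ and $F(p_0+\tau e_0)\le F(p_1)$. Quasiconvexity gives $F(p_t+(1-t)\tau e_0)\le F(p_1)$. Therefore
\[
F(p_t)\le F(p_1)-(1-t)\,d\,\frac{b-\epsilon}{b+\epsilon}.
\]

\emph{Case 2: $b:=-\ip\xi{e_1}\ge r_0/2$.} Let $\tau=d/(b-\epsilon)\le L$. Then $p_1+\tau e_1\in\mathcal K$ and $F(p_1+\tau e_1)\le F(p_0)$. Hence $F(p_t+t\tau e_1)\le F(p_0)$, and
\[
F(p_t)\le F(p_0)+t\,d\,\frac{b+\epsilon}{b-\epsilon}.
\]
Each of the two bounds implies \eqref{AC}.
\end{proof}

\begin{lem}\label{lem:harnack}
For $0<\beta\le\frac12$ there is $K_\beta\ge1$, otherwise structural, with the following property. Let $\phi$ be a primal or dual function along a segment, with $\phi\le F$ on $[0,1]$ for a constant $F$. In the dual case, suppose that all heights on the segment lie in $J_1$. In the primal case, suppose that $F\in J_1$ and $K_\beta(F-\phi(\beta))\le\epsilon_0$. Then
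\[
F-\phi(1)\le K_\beta\,(F-\phi(\beta)).
\]
For segments of length at most $\delta(\beta/2)$ one can take $K_\beta=2/\beta$.
\end{lem}

\begin{proof}
For a short segment, use \eqref{AC} with $t=\beta$, $\eta=\beta/2$, and $F$ in place of $\phi(0)$. In general, choose $N$ so that $s=(1-\beta)/N\le\beta$ and subsegments of parameter length $2s$ have length at most $\delta(1/4)$. For $t=\beta,\beta+s,\dots,1-s$, the short case on $[t-s,t+s]$ gives $F-\phi(t+s)\le4(F-\phi(t))$. So $K_\beta=4^N$ works. In the primal case, the same inequalities show inductively that the heights $\phi(t)$ remain in $J_2$.
\end{proof}

\section{The four-point estimate}\label{sec:four}

We prove Theorem \ref{thm:four} together with a refinement at small scales. Let $h>0$ satisfy
\begin{equation}\label{hyp}
\Phi(x_1,y_0),\ \Phi(x_2,y_0),\ \Phi(x_1,y_1)\le h,
\end{equation}
and put $S=S_{2h}(y_0)$. It suffices to prove $\Phi(x_2,y_1)\le Kh$. Since $\Phi$ is bounded, we may assume that $h$ is below a small universal constant.

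\begin{prop}\label{prop:small}
There is a universal $\delta_*>0$ with the following property. Assume \eqref{hyp} with $h\le\delta_*$, and $S\subset B_{\delta_*}(x_0)$. Assume also that $B_{\delta_*}(y_0)$ contains $y_1$ and all points of $Y_0$ in contact with points of $S$. Then $\Phi(x_2,y_1)\le C_n\kappa h$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:four} and Proposition \ref{prop:small}]
Multiplying $z$ by a constant, bounded above and below, we may assume $|G_z(x_0,y_0,v(y_0))|=1$. Let $A\ge1$ be such that $A^{-1}\le|G_z|\le A$ at all points that occur below. We also require that the Jacobian of each chart used vary by a factor of at most $A$ on the sets considered. A structural $A$ will do.

\emph{Step 1: a core of the section.} Use the chart $p_{y_0,v(y_0)-2h}$, in which $S$ is convex. Define
\[
S'=(1-3\theta)x_0+\theta x_1+\theta x_2+\theta S\subset S,
\]
where $\theta\in(0,\frac13]$ is a universal constant so small that $S'\subset B_r(x_0)$. Let $W$ be the compact set of points of $Y_0$ in contact with points of $S'$. Since $u$ is a weak solution and $x_0\in X_r$,
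\begin{equation}\label{mass1}
\nu(W)\ge\mu(S')\ge\lambda A^{-1}\theta^n|S|\ge\frac{\lambda\theta^n}{\Lambda A}\,\mu(S),
\end{equation}
and $\nu(W)>0$ because $|S|>0$.

Let $y\in W$ be in contact with $x'\in S'$. Let $f_y$ be as in \eqref{idf}, with $2h$ in place of $h$. Then on $S$,
\[
\Phi(\cdot,y)\le v(y)-f_y\le\Phi(\cdot,y)+2A^2h .
\]
For $i=1,2$ we can write $x'=(1-\theta)x''+\theta x_i$ with $x''\in S$. Apply Lemma \ref{lem:harnack} to $f_y$ on the segment from $x''$ to $x_i$, with $F=v(y)$. It gives
\begin{equation}\label{core}
\Phi(x_1,y),\ \Phi(x_2,y)\le Bh\quad(y\in W),\qquad B:=2A^2K_\theta .
\end{equation}

\emph{Step 2: a convex set of comparable mass.} From now on use the chart $q=q_{x_1,u(x_1)}$, and let $\ell_y$ be as in \eqref{idg}. Let $\mathcal C$ be the convex hull of $W\cup\{y_0,y_1\}$ in this chart. By (V), $\mathcal C\subset Y_0$. On $W\cup\{y_0,y_1\}$ we have $\Phi(x_1,\cdot)\le Bh$. So \eqref{idg} and Lemma \ref{lem:barrier}, with $\Sigma=S$, give
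\begin{equation}\label{upper}
\ell_y\le u+ABh\quad\text{on }S,\qquad y\in\mathcal C .
\end{equation}

Put $s=1/(8A^2B)$. Choose a universal $\tau_0\le1$ such that, on every segment $y(t)$ in $\mathcal C$ starting at $y_0$, the part $0\le t\le\tau_0$ has length at most $\delta(s)$ and satisfies $\Phi(x_1,y(t))\le h_0$. Let
\[
\tau=s\tau_0,\qquad \mathcal C'=y_0+\tau(\mathcal C-y_0)\subset\mathcal C .
\]
We claim that every point in contact with a point of $\mathcal C'$ lies in $S$.

Let $x$ belong to the boundary of $S$ relative to $X$. Then $\Phi(x,y_0)=2h$, so \eqref{idg} gives $u(x)-2Ah\le\ell_{y_0}(x)\le u(x)-h/A$. Apply Lemma \ref{lem:AC} to $\ell_{y(t)}(x)$ on $0\le t\le\tau_0$, with $\eta=s$, and use \eqref{upper} at $t=\tau_0$. For $y=y(\tau)$ we obtain
\[
\ell_y(x)\le u(x)-\frac hA+2s\Big(AB+\frac1A\Big)h<u(x).
\]
By \eqref{idg}, this means $\Phi(x,y)>\Phi(x_1,y)$. So the section $S_{\Phi(x_1,y)}(y)$ misses the relative boundary of $S$. It is connected by Lemma \ref{lem:sections}, and it contains $x_1\in S$. It therefore lies in $S$. Since it contains all points in contact with $y$, the claim follows. Consequently
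\begin{equation}\label{mass2}
\nu(\mathcal C')\le\mu(S).
\end{equation}

\emph{Step 3: conclusion.} By \eqref{mass1}, \eqref{mass2} and the bounds on $\bar\rho$,
\[
\frac{|q(W)|}{|q(\mathcal C)|}=\tau^n\frac{|q(W)|}{|q(\mathcal C')|}\ge\frac{(\theta\tau)^n}{A^2\kappa}=:2n\beta .
\]
The homothetic copy $y_1+(1-\beta)(\mathcal C-y_1)$ omits at most the fraction $n\beta$ of the volume of $q(\mathcal C)$. So it meets $W$. In other words, there is a segment $y(t)$ in $\mathcal C$ with $y(\beta)\in W$ and $y(1)=y_1$.

Put $\phi(t)=\ell_{y(t)}(x_2)$ and $F=u(x_2)+ABh$. By \eqref{upper}, $\phi\le F$. By \eqref{core} and \eqref{idg}, $\phi(\beta)\ge u(x_2)-ABh$. For small $h$, Lemma \ref{lem:harnack} gives $u(x_2)-\phi(1)\le2ABK_\beta h$. Using \eqref{idg} once more,
\[
\Phi(x_2,y_1)\le\Phi(x_1,y_1)+2A^2BK_\beta h\le(1+2A^2BK_\beta)\,h .
\]
This proves Theorem \ref{thm:four}.

Under the hypotheses of Proposition \ref{prop:small}, the sets $S$ and $\mathcal C$ have diameter at most $C\delta_*$. All values of $z$ used are within $C\delta_*$ of $v(y_0)$. For small $\delta_*$ we can therefore take $A=2$, $\theta=\frac13$, $K_\theta=6$ and $\tau_0=1$. Then $B$ and $\tau$ are numerical constants, and $\beta$ is a dimensional constant times $1/\kappa$. Decreasing $\delta_*$ further, we can take $K_\beta=2/\beta$. The last bound is then at most $C_n\kappa h$.
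\end{proof}

\section{Engulfing and H\"older regularity}\label{sec:holder}

Let $x_0\in X_r$. The choice $x_2=x_0$ in \eqref{four} gives the engulfing property
\begin{equation}\label{engulf}
\Phi(x_0,y_1)\le K_1\Phi(x_1,y_0)\qquad\text{for }(x_0,y_0),(x_1,y_1)\in\Gamma_0,
\end{equation}
with $K_1=K$. The choice $x_1=x_0$ gives
\begin{equation}\label{sum}
\Phi(x,y)\le K\big(\Phi(x,y_0)+\Phi(x_0,y)\big)\qquad\text{for }x\in X,\ y\in Y_0 .
\end{equation}

\begin{lem}\label{lem:decay}
Let $K_1,A_1\ge1$ and $h_1>0$ be universal, and assume the following.
\begin{enumerate}
\item[(a)] \eqref{engulf} holds whenever $x_0\in X_r$ and $\Phi(x_1,y_0)\le h_1$.
\item[(b)] For $(x_0,y_0),(x,y)\in\Gamma_0$ with $x_0\in X_{r}$ and $|x-x_0|\le h_1$, we have
$|G_z(x_0,y_0,v(y_0))|\le A_1|G_z(x_0,y,H(x_0,y,u(x_0)))|$.
\end{enumerate}
Then \eqref{strict} holds for all $(x_0,y_0)\in\Gamma_0$ with $x_0\in X_{2r}$, with $\alpha=1/(8A_1K_1)$.
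\end{lem}

\begin{proof}
Put $L=A_1K_1$ and $\alpha_1=1/(4L)$. Let $\eta>0$ be small in terms of $L$.

\emph{Step 1: decay along short segments.} Let $y_t$ be a segment in $Y_0$ starting at $y_0$, with respect to $(x_0,u(x_0))$. Let $x_t$ be a segment starting at $x_0$, with respect to $(y_0,v(y_0))$. Let $V_t$ denote either $\Phi(x_0,y_t)$ or $\Phi(x_t,y_0)$. We claim that if the segment is shorter than a universal constant, then
\begin{equation}\label{decay}
V_{1/2}\le2^{-1-\alpha_1}V_1 .
\end{equation}

In the first case, let $x\in X_0$ be in contact with $y_{1/2}$. As $\Phi$ is Lipschitz, $\Phi(x,y_0)\le h_1$, so $\Phi(x,y_0)\ge V_{1/2}/K_1$ by (a). Put
\[
\phi(t)=G(x,y_t,H(x_0,y_t,u(x_0)))-u(x)=\omega'_t\,\big(V_t-\Phi(x,y_t)\big),
\]
where we used \eqref{idg}. On a short segment, $\omega'_t/\omega'_0\in[1-\eta,1+\eta]$.

In the second case, $x_{1/2}\in X_r$. Let $y\in Y_0$ be in contact with $x_{1/2}$. Applying (a) with base pair $(x_{1/2},y)$ gives $\Phi(x_0,y)\ge V_{1/2}/K_1$. Put
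\[
\phi(t)=H(x_t,y,G(x_t,y_0,v(y_0)))-v(y)=\omega_tV_t-\Phi(x_t,y),
\]
where we used \eqref{idf} with $h=0$. Again $\omega_t/\omega_0\in[1-\eta,1+\eta]$, and $\omega_0\le A_1$ by (b).

In both cases, after dividing $\phi$ by $\omega'_0$ or $\omega_0$, we have
\[
\phi(0)\le-V_{1/2}/L,\qquad\phi(\tfrac12)\ge(1-\eta)V_{1/2},\qquad\phi(1)\le(1+\eta)V_1 .
\]
Lemma \ref{lem:AC} now gives
\[
\Big(1-\eta+\frac{1-2\eta}{2L}\Big)V_{1/2}\le\Big(\frac12+\eta\Big)(1+\eta)V_1 .
\]
For small $\eta$ this yields $V_{1/2}\le\frac12(1+\alpha_1)^{-1}V_1$. Since $1+\alpha_1\ge2^{\alpha_1}$, we obtain \eqref{decay}.

\emph{Step 2: balls on which $\Phi$ is small.} The convex set $q_{x_0,u(x_0)}(Y_0)$ has bounded diameter. Its volume is at least $c$, because $\nu(Y_0)=\mu(X)\ge\lambda|X\cap B_r(x_0)|$. So it contains a ball of radius $c$. The same is true of a convex piece of $X$ at $x_0$. Contract these balls toward $y_0$ and $x_0$, and iterate \eqref{decay}. For every small $t>0$ we obtain balls $D\subset X\cap B_{Ct}(x_0)$ and $\bar D\subset Y_0\cap B_{Ct}(y_0)$, of radius $ct$, with
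\[
\Phi(\cdot,y_0)\le Ct^{1+\alpha_1}\ \text{ on }D,\qquad\Phi(x_0,\cdot)\le Ct^{1+\alpha_1}\ \text{ on }\bar D .
\]

\emph{Step 3: conclusion.} Suppose $x\in X$ and $\Phi(x,y_0)\le t^{1+\alpha_1}$. By \eqref{sum}, $\Phi(x,\cdot)\le Ct^{1+\alpha_1}$ on $\bar D$. By \eqref{idg}, the function $g(y)=G(x,y,H(x_0,y,u(x_0)))$ satisfies $|g-u(x)|\le Ct^{1+\alpha_1}$ on $\bar D$. By \eqref{gradsize}, $|Dg|\ge c|x-x_0|$ throughout $\bar D$, so the oscillation of $g$ there is at least $ct|x-x_0|$. Hence $|x-x_0|\le Ct^{\alpha_1}$.

Similarly, suppose $y\in Y_0$ and $\Phi(x_0,y)\le t^{1+\alpha_1}$. By \eqref{sum} and \eqref{idf}, the function $f=H(\cdot,y,G(\cdot,y_0,v(y_0)))$ has oscillation at most $Ct^{1+\alpha_1}$ on $D$. Since $|Df|\ge c|y-y_0|$ there, $|y-y_0|\le Ct^{\alpha_1}$.

This proves \eqref{strict} with exponent $\alpha_1/(1+\alpha_1)\ge\alpha_1/2$ when its right sides are small. Otherwise \eqref{strict} is trivial.
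\end{proof}

\subsection{Proof of Theorems \ref{thm:local} and \ref{thm:global}}
First apply Lemma \ref{lem:decay} with $K_1=K$ and a structural $A_1$. We obtain \eqref{strict} on $X_{2r}$ with some universal exponent $\alpha_0>0$. Let $x_0\in X_{2r}$. For $y\in Y_0$ in contact with $x$, we have $\Phi(x_0,y)\le C|x-x_0|$. Therefore
\[
S_{2h}(y_0)\subset B_{Ch^{\alpha_0}}(x_0),\qquad|y-y_0|\le C|x-x_0|^{\alpha_0}.
\]
So if $(x_1,y_1)\in\Gamma_0$ and $\Phi(x_1,y_0)\le h\le h_1$, with $h_1$ small and universal, then Proposition \ref{prop:small} applies with $x_2=x_0$. Thus (a) holds on $X_{2r}$ with $K_1=C_n\kappa$. The same bound on $|y-y_0|$ gives (b) with $A_1=2$. A second application of Lemma \ref{lem:decay} gives \eqref{strict} on $X_{4r}$, with $\alpha=c_n/\kappa$. As $r$ is arbitrary, \eqref{strict} is proved.

The uniqueness of $T(x_0)$ follows from \eqref{strict}. So does \eqref{holder}, because
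\[
\Phi(x',T(x))\le C\min\{|x-x'|,\ |T(x)-T(x')|\}.
\]
Write $m_x=G(\cdot,T(x),v(T(x)))$. Points $x\in X$ near $x_0\in X_r$ lie in $X_{r/2}$, and
\[
m_{x_0}(x)-m_{x_0}(x_0)\le u(x)-u(x_0)\le m_x(x)-m_x(x_0).
\]
Since $T$ is continuous, $u$ is differentiable at $x_0$, with $Du(x_0)=D_xG(x_0,y_0,v(y_0))=q_{x_0,u(x_0)}(y_0)$. By (I), $D_xG$ is Lipschitz in $(y,z)$. This gives the stated regularity of $Du$ and proves Theorem \ref{thm:local}. Theorem \ref{thm:global} is the case $X_r=X$, $Y_0=Y$. \qed

\section{Sobolev regularity up to the boundary}\label{sec:sobolev}

We now assume the hypotheses of Theorem \ref{thm:sobolev}. The argument follows the scheme of \cite{DFS}, which was adapted to transport costs in \cite{DF} and to the boundary, for the quadratic cost, in \cite{SY}. The estimates of the previous sections provide the required information on sections.

The function $u$ is supported at every point by a function with bounded $C^2$ norm, so it is semiconvex. Choose $C_0$ such that the measure $\sigma=\Delta u+C_0\,dx$ on $\intr X$ satisfies $\sigma\ge dx+c|D^2u|$. Let $w\ge1$ be the density of its absolutely continuous part, and let $d(x)$ be the distance to $\partial X$.

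If $B_{2s}(x)\subset X$, integration by parts against a cutoff and the $C^{1,\alpha}$ estimate give $\sigma(B_s(x))\le Cs^{n-1+\alpha}$. The layer $\{4s\le d\le8s\}$ is covered by $Cs^{1-n}$ such balls. Summing over dyadic $s$, we get
\begin{equation}\label{layer}
\sigma(\{0<d\le s\})\le Cs^\alpha,\qquad\sigma(\intr X)\le C .
\end{equation}

\subsection{Properties of sections}
Write $S(x,h)=S_h(T(x))$ and $K_2=3K$. Now \eqref{four} holds for all points of $X$ and $Y$. Together with \eqref{strict} and the Lipschitz bound on $\Phi$, it gives, for $h\le1$,
\begin{gather}
S(x,h)\cap S(x',h)\ne\emptyset\ \Longrightarrow\ S(x',h)\subset S(x,K_2h),\label{ball}\\
S(x,h)\subset B_{Ch^\alpha}(x),\qquad|S(x,h)|\ge ch^n.\label{size}
\end{gather}
We also have
\begin{equation}\label{doubling}
|S(x_0,2h)|\le C|S(x_0,h)| .
\end{equation}
It suffices to check this for small $h$. Let $y_0=T(x_0)$, let $x_t$ be a segment in the convex set $S(x_0,2h)$ starting at $x_0$, and let $y=T(x_{1/4})$. Use \eqref{idf} with $2h$ in place of $h$, noting that $\omega=1+o(1)$ as $h\to0$. The function $\phi(t)=f_y(x_t)-v(y)$ satisfies $\phi(0)\le-2h(1-o(1))$ and $\phi(1)\le0$. Lemma \ref{lem:AC}, with $\eta=\frac18$, gives $2h-\Phi(x_{1/4},y_0)\ge(\frac54-o(1))h$. So $S(x_0,h)$ contains the contraction of $S(x_0,2h)$ toward $x_0$ by the factor $\frac14$, which proves \eqref{doubling}.

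Since $G\in C^3$, dual functions are $C^2$ in their charts. Apply \eqref{AC} with $t=\frac12$ on segments of length $L\to0$, with $\eta=CL$. At interior points, for unit vectors $e$, this gives
\begin{equation}\label{ode}
\partial_{ee}f\ge-C|\partial_ef| .
\end{equation}
By Gronwall's inequality, if $\partial_ef=b>0$ at a point of a segment with direction $e$, then $\partial_ef\ge cb$ at all later points.

\begin{lem}\label{lem:hessian}
Let $S=S(x_0,h)$, with $h\le c$ and $S(x_0,2h)\subset\intr X$. Then $w\ge c\,\sigma(S)/|S|$ on a subset of $S$ of measure at least $c|S|$.
\end{lem}

\begin{proof}
Let $y_0=T(x_0)$, and let $m$ and $f_y$ be as in \eqref{idf}. The symbols $\nabla$ and $\partial_i$ refer to the chart $p=p_{y_0,v(y_0)-h}$. By John's lemma, we may choose orthonormal coordinates, with basis $e_i$, so that
\[
Q:=\prod_{i=1}^n[-r_i,r_i]\subset p(S)\subset C_nQ,\qquad r_1=\min_ir_i .
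\]
Let $y=T(x)$ with $x\in S(x_0,2h)$. By \eqref{four} and \eqref{idf}, $0\le v(y)-f_y\le Ch$ on $S$. Hence \eqref{ode} and \eqref{gradsize} give
\begin{equation}\label{slope}
|\partial_if_y|\le Ch/r_i\ \text{ on }\tfrac12Q,\qquad|y-y_0|\le Ch/r_1 .
\end{equation}

\emph{Step 1: an upper bound for $\sigma(S)$.} On $S(x_0,2h)$, both $|D_x\Phi(x,y_0)|$ and $|D(u-m)(x)|$ are at most $C(|T(x)-y_0|+h)\le Ch/r_1$. Integrate $\Delta(u-m)$ by parts against $\min\{1,(2-\Phi(\cdot,y_0)/h)_+\}$, and use \eqref{doubling}. The result is
\begin{equation}\label{sigmaS}
\sigma(S)\le C(1+h/r_1^2)\,|S| .
\end{equation}

\emph{Step 2: a lower bound for the volume.} Let $x_i$ maximize the $i$th coordinate on $p(S)$, and put $y_i=T(x_i)$. Then $u(x_i)=m(x_i)$ and $y_i\ne y_0$. By \eqref{grad}, $\nabla f_{y_i}(x_i)$ is a nonzero positive multiple of $\nabla(u-m)(x_i)$, and hence of $e_i$. By \eqref{idf}, $f_{y_i}(x_i)-f_{y_i}(x_0)\ge ch$. Using \eqref{ode} on the segment from $x_0$ to $x_i$, we get
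\[
ch\le\ip{\nabla f_{y_i}(x_i)}{p(x_i)-p(x_0)}\le Cr_i|\nabla f_{y_i}(x_i)| .
\]
By \eqref{grad} again, $\nabla f_{y_i}(x_i)=y_i-y_0+o(|y_i-y_0|)$ as $h\to0$. So the vectors $y_i-y_0$ are almost orthogonal, with lengths at least $ch/r_i$. The simplex spanned by $y_0,\dots,y_n$ in the chart $q_{x_0,u(x_0)}$ thus has volume at least $c\prod_i(h/r_i)$.

At its vertices, $\Phi(x_0,\cdot)\le Ch$ by \eqref{engulf}. Hence $G(\cdot,y,H(x_0,y,u(x_0)))\le u+Ch$ on $X$ for each vertex $y$. By Lemma \ref{lem:barrier} the same holds for every $y$ in the simplex. Evaluating at $T^{-1}(y)$ gives $\Phi(x_0,y)\le Ch$, and then \eqref{engulf} gives $T^{-1}(y)\in S(x_0,Ch)$. The density bounds and \eqref{doubling} show that the simplex has volume at most $C|S|$. Therefore
\begin{equation}\label{volume}
\prod_ir_i^2\ge ch^n .
\end{equation}

\emph{Step 3: a lower bound for $w$.} At almost every $x\in S$, the gradient of $u$ is differentiable. At such a point put $y=T(x)$, $\hat m=G(\cdot,y,v(y))$, and $M(x)=\nabla^2(u-\hat m)(x)\ge0$. The identity $Du=q_{x,u}(T)$ shows that $T$ is differentiable at $x$ and that $D^2(u-\hat m)(x)=E\,DT(x)$. Since $|T(B)|\ge c|B|$ for all balls $B\subset X$, we have $|\det DT(x)|\ge c$. As $D(u-\hat m)(x)=0$, the change of chart gives
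\[
\det M\ge c,\qquad w\ge cM_{11}.
\]

Next, $\hat m-m=\chi\,(f_y-v(y))$, where
\[
\chi=\int_0^1\big|G_z\big(\cdot,y,v(y)+t(f_y-v(y))\big)\big|\,dt
\]
is positive and bounded in $C^2$. By \eqref{ode} and \eqref{slope}, $\partial_{ii}(\hat m-m)\ge-Ch/r_i$ on $\frac12Q$. The function $u$ is semiconvex in the $C^2$ chart $p$. So, as measures on the interior of $\frac12Q$,
\[
\partial_{ii}(u-m)\ge M_{ii}-Ch/r_i .
\]
Test this against a cutoff equal to $1$ on $\frac14Q$, and use $|u-m|\le Ch$ on $S$. We get $\int_{Q/4}M_{ii}\le C|Q|h/r_i^2$. Hence, on at least half of $\frac14Q$, we have $M_{ii}\le Ch/r_i^2$ for all $i$. On that set, Hadamard's inequality and \eqref{volume} give
\[
M_{11}\ge c\prod_{i\ge2}\frac{r_i^2}{h}\ge\frac{ch}{r_1^2}.
\]
Since $w\ge1$, the lemma follows from \eqref{sigmaS}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sobolev}}
Put $\av(x,h)=\sigma(S(x,h))/|S(x,h)|$, and let $t$ be large. By \eqref{layer} and \eqref{size}, we can choose universal $C_1,C_2$ so that the following holds. With
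\[
h^j=C_1t^{-1/n}K_2^{-j},\qquad \Omega_t=\{d\ge C_2t^{-\alpha/n}\},
\]
we have $\av(x,h^0)\le t$ and $S(x,2h^0)\subset\intr X$ for all $x\in\Omega_t$. Let $D_t$ be the set of $x\in\Omega_t$ with $\av(x,h^j)>t$ for some $j\ge1$.

For $x\in D_t$ take the least such $j=j(x)$. By \eqref{doubling},
\[
\sigma(S(x,h^{j-1}))\le Ct\,|S(x,h^j)|,\qquad t<\av(x,h^j)\le Ct .
\]
By Lemma \ref{lem:hessian} and Chebyshev's inequality, there is a universal $N>1$ such that $t/N<w\le Nt$ on a fixed fraction of $S(x,h^j)$. Therefore
\[
\sigma(S(x,h^{j-1}))\le C\int_{S(x,h^j)\cap\{t/N<w\le Nt\}}w\,dx .
\]
Select a maximal disjoint family of the sections $S(x,h^{j(x)})$, in order of increasing $j$. By \eqref{ball}, the corresponding sections $S(x,h^{j(x)-1})$ cover $D_t$. Hence
\begin{equation}\label{cover}
\sigma(D_t)\le C\int_{\{t/N<w\le Nt\}}w\,dx .
\end{equation}

Now let $F\subset\Omega_t\setminus D_t$ be compact. Fix $j$, and select a maximal disjoint family of sections $S(x,h^j)$ with $x\in F$. The same covering argument bounds $\sigma(F)$ by $Ct$ times the measure of the $C(h^j)^\alpha$-neighborhood of $F$. Letting $j\to\infty$ and enlarging $N$, we get $\sigma\le Nt\,dx$ on $\Omega_t\setminus D_t$.

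Let $\sigma^s$ be the singular part of $\sigma$, and put $\Psi(t)=\sigma^s(\intr X)+\int_{\{w>t\}}w\,dx$. The last bound, \eqref{cover} and \eqref{layer} give
\[
\Psi(Nt)\le\sigma(D_t)+\sigma(\intr X\setminus\Omega_t)\le C\big(\Psi(t/N)-\Psi(Nt)\big)+Ct^{-\alpha^2/n}.
\]
Thus $\Psi(Nt)\le\frac{C}{C+1}\Psi(t/N)+t^{-\alpha^2/n}$ for all large $t$. Iterating, we get $\Psi(t)\le Ct^{-2\epsilon}$ for a universal $\epsilon>0$. It follows that $\sigma^s=0$ and
\[
\int_Xw^{1+\epsilon}\,dx=\epsilon\int_0^\infty t^{\epsilon-1}\Psi(t)\,dt\le C .
\]
Since $|D^2u|\le Cw$, the theorem is proved. \qed

\end{document}
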